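\documentclass{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Gnd}{\mathcal{G}(n,d)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{Embedding expanders in groups without a girth assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which bounded degree graphs admit graphical small cancellation labellings: they are exactly those with at most exponentially many cycles of each length. We use this to decide when a family of random regular graphs embeds in a group. If polynomially many graphs of each size are sampled, then almost surely the family coarsely embeds in a finitely generated group. If more are sampled, then almost surely it does not embed even weakly in any countable group.

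We also show that Margulis-type expanders from higher rank lattices do not weakly embed in any direct limit of hyperbolic groups. The question of whether some expander with geometric property (T) coarsely embeds in a group is not settled here.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about which sequences of finite graphs can be found inside groups. Such embeddings are what turn the index theory of expanders into statements about the Baum-Connes conjecture \cite{HLS,WY1,WY2}. The constructions of Gromov \cite{Gromov}, Arzhantseva--Delzant \cite{AD} and Osajda \cite{Osajda} need graphs whose girth tends to infinity and is comparable to the diameter. Willett and Yu point to this girth assumption as the barrier to embedding other expanders \cite[Corollary 7.4]{WY2}.

Our first theorem gives the exact scope of the small cancellation method. Say that a graph has \emph{few cycles} if there is a constant $C$ such that for every $L$ it contains at most $C^L$ cycles of length at most $L$.

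\begin{theorem}\label{labthe}
Let $\Theta$ be a bounded degree graph, possibly infinite or disconnected. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Theta$ has few cycles.
\item For every $\lambda\in(0,1]$, $\Theta$ has a $C'(\lambda)$ labelling by a finite alphabet.
\item For some $\lambda\in(0,1]$, $\Theta$ has a $C'(\lambda)$ labelling by a finite alphabet.
\end{enumerate}
If these hold, there is a finitely generated group in whose Cayley graph every component of $\Theta$ embeds isometrically.
\end{theorem}

This contains the labelling theorem of Osajda \cite{Osajda}, for which Esperet and Giocanti \cite{EG} obtained an optimal alphabet size. It needs no relation between girth and diameter, and it allows cycles of very different lengths to overlap.

A random regular graph has short cycles with probability bounded away from zero, so a sequence of them has no small cancellation labelling. The main purpose of the paper is to decide when such a sequence nonetheless embeds in a group.

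\begin{theorem}\label{ranthe}
Fix $d\geq 3$, and let $m:\N\to\N$ have infinite support, contained in the set of $n>d$ with $dn$ even. Let $X$ be the space of graphs consisting of $m(n)$ independent random connected $d$-regular graphs on $n$ vertices, for each $n$.
\begin{enumerate}[(i)]
\item If $m$ is bounded by a polynomial, then almost surely $X$ coarsely embeds in a finitely generated group. The embedding is uniformly bi-Lipschitz on the individual graphs.
\item Otherwise, almost surely $X$ does not weakly embed in any countable group. Moreover, $X$ then contains an expander with the same property.
\end{enumerate}
\end{theorem}

The group in part (i) depends on the sample, and part (ii) excludes all groups at once. Higher index theory for random graphs was studied by Willett \cite{Willett}, using results of Mendel and Naor \cite{MN} on their local sparsity. A simple form of local sparsity is used here too. Counting obstructions to embedding graphs in groups are due to Bonnet--Geniet--Tessera--Thomass\'{e} \cite{BGTT} and Tucker-Drob \cite{TD}. These compare the exponentially many subgraphs of a Cayley graph with the superexponentially many regular graphs. Part (ii) develops the same idea, but applies to weak embeddings and to any superpolynomial number of graphs.

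The rest of the paper concerns Margulis-type expanders built from property (T) groups. Willett and Yu ask whether an expander with geometric property (T) can be coarsely embedded in a countable group \cite[Problem 7.7]{WY2}. We do not solve this problem. What we prove is a restriction on the possible targets (Theorem \ref{tthe}). For example, the graphs $SL_3(\Z/n\Z)$ do not weakly embed in any direct limit of hyperbolic groups. Thus for these expanders no iterated small cancellation construction through hyperbolic groups can succeed, with or without a girth assumption.

\subsection*{Outline of the piece}

Section \ref{notsec} fixes notation. Section \ref{stratsec} states the ingredients of Theorem \ref{ranthe} and deduces the theorem from them. Section \ref{labsec} proves Theorem \ref{labthe}. Section \ref{foldsec} shows how to fold up isolated short cycles, and how to recover the lost information with a map to $\Z^N$. Section \ref{countsec} contains the estimates on random graphs.

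Section \ref{tsec}, which is independent of the others, treats property (T) and lists some problems.

\section{Notation}\label{notsec}

We use the following conventions.

\begin{itemize}
\item Graphs are countable, without loops or multiple edges. A \emph{path} is a sequence of consecutive oriented edges with no backtracking. A \emph{cycle} is an embedded circle. The \emph{rank} of a finite connected graph is its first Betti number.
\item $X=\sqcup G_i$. A space of graphs: the $G_i$ are finite connected graphs of uniformly bounded degree whose sizes tend to infinity. Each has its edge metric, and $d(G_i,X\setminus G_i)\to\infty$.
\item A \emph{weak embedding} of $X$ in a countable group $\Ga$ is a sequence of maps $\phi_i:G_i\to\Ga$ with two properties. The elements $\phi_i(x)^{-1}\phi_i(y)$, for $x,y$ adjacent, lie in one finite set; and $\max_{g}|\phi_i^{-1}(g)|/|G_i|\to0$. Every coarse embedding is a weak embedding.
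\item A \emph{labelling} of $\Theta$ by an alphabet $A$ assigns an element of $A\sqcup A^{-1}$ to each oriented edge, with opposite edges receiving inverse labels. It is \emph{reduced} if the edges leaving any one vertex have distinct labels.
\item A \emph{piece} is a path that has the same label as some other path. A reduced labelling is $C'(\lambda)$ if every piece contained in a cycle $\gamma$ has length less than $\lambda|\gamma|$.
\item $\Ga(\Theta)$. The group generated by $A$, with the labels of the cycles of $\Theta$ as relators.
\item $\Gnd$. The uniform distribution on connected $d$-regular graphs with vertex set $\{1,\dots,n\}$.
\end{itemize}

\section{Strategy for the proof}\label{stratsec}

In this section we reduce Theorem \ref{ranthe} to Theorem \ref{labthe} and three propositions. For part (i), the idea is to embed a random graph in the product of a graph of logarithmic girth with a free abelian group, and then apply small cancellation theory to the first factor.

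The result we need from small cancellation theory is due to Gruber and Sisto \cite[Lemma 2.15]{GS}; see also \cite{Ollivier,Gruber}.

\begin{theorem}\label{scthe}
If $\Theta$ has a $C'(1/6)$ labelling by $A$, then the label-preserving maps from the components of $\Theta$ to the Cayley graph of $\Ga(\Theta)$ with respect to $A$ are isometric embeddings. \qed
\end{theorem}

\begin{definition}
A graph is \emph{$(k,L)$-sparse} if each of its connected subgraphs with at most $L$ edges has rank at most $k$.
\end{definition}

The first proposition is deterministic.

\begin{proposition}\label{foldprop}
Let $k\geq1$ and $g\geq2$ be integers, and let $G$ be a finite connected $(k,4kg)$-sparse graph of degree at most $d$. Then there is a connected graph $H$ with $|H|\leq|G|$, degree at most $6kd+2$ and no cycle of length at most $g$, and there are maps $\pi:G\to H$ and $\psi:G\to\Z^{27k}$, such that
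$$
\frac{d_G(x,y)}{8k+1}\leq d_H(\pi(x),\pi(y))+\|\psi(x)-\psi(y)\|_\infty\leq(2k+1)\,d_G(x,y)
$$
for all vertices $x,y$.
\end{proposition}

The other two are about a single random graph $G$ with distribution $\Gnd$.

\begin{proposition}\label{sparseprop}
For every $d\geq3$ and $a>0$ there is $k$ such that, for all large $n$, the probability that $G$ is not $(k,\log n)$-sparse is at most $n^{-a}$.
\end{proposition}

Let $(B,o)$ be a finite rooted graph. Call a map $\phi:\{1,\dots,n\}\to B$ an \emph{$\epsilon$-spread map from $G$} if $\phi(1)=o$, adjacent vertices of $G$ go to equal or adjacent vertices of $B$, and every fibre has at most $\epsilon n$ points.

\begin{proposition}\label{countprop}
For every $d\geq3$ and $D\geq1$ there are $\epsilon>0$ and $n_0$ with the following property. If $n\geq n_0$ and $(B,o)$ has degree at most $D$, then the probability that there is an $\epsilon$-spread map from $G$ to $B$ is at most $2^{-n}$.
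\end{proposition}

\begin{proof}[Proof of Theorem \ref{ranthe}, assuming Theorem \ref{labthe} and these propositions]
(i) Say $m(n)\leq n^a$ for large $n$. By Proposition \ref{sparseprop} and the Borel--Cantelli lemma, there is $k$ such that almost surely all but finitely many of the graphs $G_i$ are $(k,\log|G_i|)$-sparse. Apply Proposition \ref{foldprop} to these, with $g=\lfloor(\log|G_i|)/4k\rfloor$, to get $H_i$, $\pi_i$ and $\psi_i$. For the finitely many graphs to which it does not apply, take $H_i=G_i$ and $\psi_i=0$.

Apart from these exceptions, $H_i$ can contain a cycle of length at most $L$ only if $|G_i|\leq e^{4kL}$. As $m$ is polynomially bounded, the total number of vertices in such graphs is at most exponential in $L$. The degrees are bounded, so $\Theta=\sqcup H_i$ has few cycles.

Theorem \ref{labthe} gives a finitely generated group $\Ga$ containing each $H_i$ isometrically. The maps $(\pi_i,\psi_i):G_i\to\Ga\times\Z^{27k}$ are then uniformly bi-Lipschitz. Translate them in the second factor so that the distance from the $i$th image to all the others tends to infinity. The result is a coarse embedding of $X$.

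(ii) There is $c>0$ such that a random $d$-regular graph has Cheeger constant at least $c$ with probability tending to one \cite{Bol88}. Call such graphs \emph{good}. A good graph on $n$ vertices has diameter at most $\beta\log n$, where $\beta$ depends only on $d$.

Fix $D$, and take $\epsilon$ from Proposition \ref{countprop}. Let $\mathcal{B}_n$ be the set of isomorphism classes of connected rooted graphs of degree at most $D$ in which every vertex is within $\beta\log n$ of the root. Each has at most $n^b$ vertices, where $b=\beta\log(D+1)$. Listing the neighbours of each vertex shows that $|\mathcal{B}_n|\leq\exp(n^{b+1})$ for large $n$.

For $B\in\mathcal{B}_n$, call a graph \emph{$B$-exceptional} if it is not good, or if it has an $\epsilon$-spread map to $B$. For large $n$ this has probability at most $1/16$, uniformly in $B$. The probability that at least half of the $m(n)$ graphs of size $n$ are $B$-exceptional is therefore at most
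$$
2^{m(n)}16^{-m(n)/2}=2^{-m(n)}.
$$
There are infinitely many $n$ with $m(n)\geq n^{b+2}$, and $|\mathcal{B}_n|2^{-m(n)}$ is summable over these $n$. Hence, almost surely, the following holds for every $D$: there are infinitely many $n$ such that for every $B\in\mathcal{B}_n$, some sampled graph of size $n$ is good and has no $\epsilon$-spread map to $B$.

The good graphs in $X$ form an expander. Suppose that $(\phi_i)$ weakly embeds it in a countable group $\Ga$. Choose a finite symmetric set $F\subseteq\Ga$ containing $\phi_i(x)^{-1}\phi_i(y)$ for all adjacent $x,y$, and put $D=|F|$. After a left translation, $\phi_i(1)=e$. Every good graph of size $n$ then maps into the same element of $\mathcal{B}_n$, namely the ball of radius $\beta\log n$ about $e$ in the Cayley graph of $\langle F\rangle$ with respect to $F$. For large $n$ all of these maps are $\epsilon$-spread, which is a contradiction. So this expander, and hence $X$, has no weak embedding.
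\end{proof}

\begin{remark}
The proof of (ii) uses only that the target has one isomorphism type of ball of each radius. It therefore also excludes weak embeddings in locally finite vertex-transitive graphs.
\end{remark}

The next three sections supply the missing proofs.

\section{Labelling graphs with few cycles}\label{labsec}

The aim of this section is to prove Theorem \ref{labthe}. As in \cite{Osajda}, the labelling is a product of two labellings, dealing respectively with comparable and with widely separated scales, and it is found using the Lov\'{a}sz local lemma. The new point is to measure scale by a Lipschitz function on the graph, in place of the girth of a component.

Let $\Theta$ have few cycles and degree at most $D$. Fix $\lambda\in(0,1]$ and an integer $M\geq1/\lambda$. Define the \emph{height} of a vertex by
$$
h(v)=\inf\{|\gamma|+d(v,\gamma)~|~\gamma\text{ a cycle in }\Theta\}\in\N\cup\{\infty\}.
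$$
The height of an edge is the smaller of the heights of its endpoints. Along a path of length $t$, the height is either constantly infinite or varies by at most $t$. A vertex of height at most $L$ is within distance $L$ of a cycle of length at most $L$. Hence there is $C_1$ such that
\begin{equation}\label{height}
|\{v~|~h(v)\leq L\}|\leq C_1^L\quad\text{for all }L.
\end{equation}

\begin{definition}
Let $t\geq1$. A path of length $t$ is \emph{critical} if it repeats no edge and all of its vertices have height at most $Mt$. A path of length $t$ is \emph{near} if its initial vertex has height at most $(2M+1)t$, and \emph{far} otherwise.
\end{definition}

Write $E$ for the set of unoriented edges of $\Theta$, and $P_i\in E$ for the $i$th edge of a path $P$.

\begin{lemma}\label{nearlem}
For all large $q$ there is $f_1:E\to\{1,\dots,q\}$ with the following property. If $P$ is critical, $Q$ is near and of the same length, and $P_i\neq Q_i$ for every $i$, then $f_1(P_i)\neq f_1(Q_i)$ for some $i$.
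\end{lemma}

\begin{proof}
Choose the values of $f_1$ independently and uniformly. Fix such a pair $(P,Q)$ of length $t$, and consider the equivalence relation on the edges of $P$ and $Q$ generated by $P_i\sim Q_i$. There are at least $t$ such edges, and every class has at least two elements. So $f_1$ is constant on all classes with probability at most $q^{-t/2}$.

By line \eqref{height}, there are at most $(C_1^{2M+1}D)^{2t}$ pairs of length $t$. For large $q$, the sum of the probabilities over all pairs of all lengths is less than one.
\end{proof}

There may be infinitely many far paths of a given length, so they need a different argument.

\begin{lemma}\label{farlem}
For all large $q$ there is $f_2:E\to\{1,\dots,q\}$ with the following property. If $P$ is critical and $Q$ is far and of the same length, then $f_2(P_i)\neq f_2(Q_i)$ for some $i$.
\end{lemma}

\begin{proof}
Say that an edge has \emph{level} $j$ if its height is in $[2^j,2^{j+1})$, and level $\infty$ if its height is infinite.

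Let $(P,Q)$ be a pair as in the statement, of length $t$. All vertices of $Q$ have height greater than $2Mt$. This has two consequences. First, $Q$ repeats no vertex, since otherwise it would contain a cycle of length at most $t$, and the vertices of that cycle would have height at most $t$. Second, the edges of $Q$ occupy at most two levels, since their heights exceed $2t$ and differ by at most $t$.

Assign to $(P,Q)$ a level $j$ that contains at least $t/2$ edges of $Q$. Then $2^{j+1}>2Mt$, so every edge of $P$ has level less than $j$.

We define $f_2$ one level at a time, in increasing order, with level $\infty$ last. Suppose that it is defined below level $j$, and choose its values on level $j$ independently and uniformly. For each pair assigned to $j$, let $B_{P,Q}$ be the event that $f_2(Q_i)=f_2(P_i)$ whenever $Q_i$ has level $j$. The values $f_2(P_i)$ are already fixed. So $B_{P,Q}$ has probability at most $q^{-t/2}$, and it depends only on the values at edges of $Q$.

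There are at most $(C_1^MD)^t$ critical paths of length $t$, and at most $2tD^t$ paths of length $t$ through a given edge. Each edge is thus involved in at most $C_2^t$ events of length $t$, where $C_2$ does not depend on $j$ or $q$. Take $q\geq16$ so large that
$$
\sum_{t\geq1}(C_2q^{-1/4})^t\leq\frac12,
$$
and give an event $B$ of length $t$ the weight $w(B)=q^{-t/4}$. For any one edge, the product of $1-w(B')$ over the events $B'$ involving it is at least $1/2$. Writing $B'\sim B$ when the two events involve a common edge, we get
$$
w(B)\prod_{B'\sim B}(1-w(B'))\geq q^{-t/4}2^{-t}\geq q^{-t/2}\geq\mathbb{P}(B).
$$
This is the hypothesis of the local lemma \cite[Lemma 5.1.1]{AS}, so any finite family of the events can be avoided. By compactness they can all be avoided, and this defines $f_2$ on level $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{labthe}]
Assume (i). Orient the edges arbitrarily, and choose a colouring $f_0:E\to\{1,\dots,2D\}$ in which edges with a common vertex have different colours. Give a positively oriented edge $e$ the label $(f_0(e),f_1(e),f_2(e))$. This is a reduced labelling by a finite alphabet.

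Suppose that $P$ and $Q$ are paths with the same label, and that $P_i=Q_i$ for some $i$. They traverse this edge in the same direction, because the labels agree. As the labelling is reduced, it follows that $P=Q$. Distinct paths with the same label therefore satisfy $P_i\neq Q_i$ for all $i$. In particular, subpaths of pieces are pieces.

If $C'(\lambda)$ fails, there is thus a cycle $\gamma$ containing a piece $P$ of length $t=\lceil\lambda|\gamma|\rceil\leq|\gamma|$. The vertices of $P$ have height at most $|\gamma|\leq Mt$, so $P$ is critical. Let $Q\neq P$ have the same label. If $Q$ is near, this contradicts Lemma \ref{nearlem}, and if it is far, Lemma \ref{farlem}. So (i) implies (ii), and (ii) clearly implies (iii).

Assume (iii), with alphabet $A$. A path going once round a cycle cannot be a piece. Different cycles therefore carry different words, and there are at most $(4|A|)^L$ cycles of length at most $L$. This is (i).

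The last statement follows from (ii) and Theorem \ref{scthe}.
\end{proof}

\section{Folding short cycles}\label{foldsec}

In this section we prove Proposition \ref{foldprop}. Fix $G$, $k$, $g$ and $d$ as in its statement. We first collect the short cycles into well separated subgraphs.

Given a family of vertex-disjoint connected subgraphs of $G$, called \emph{cores}, an \emph{ear} is a path of positive length with the following properties: none of its edges is in a core; its endpoints, which may coincide, are in cores; and its interior vertices are distinct and are not in cores.

\begin{lemma}\label{corelem}
There is a family of cores such that:
\begin{enumerate}[(i)]
\item each core has rank at most $k$, at most $2kg$ edges, and minimum degree at least two;
\item every cycle of length at most $g$ meets a core;
\item every ear has length greater than $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
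Start with the empty family. If a cycle violates (ii), make it a new core. If an ear violates (iii), adjoin it to the core or cores that it meets, obtaining a single core. Each move uses new edges, so the process stops. It never creates a vertex of degree one.

A core of rank $\rho$ always has at most $(2\rho-1)g$ edges. Indeed, this is true for a new cycle. An ear on one core adds one to the rank and at most $g$ edges. An ear joining two cores adds their ranks and contributes at most $g$ edges.

If all ranks are at most $k$ before a move, then the core produced by the move has rank at most $2k$, and hence fewer than $4kg$ edges. By sparsity its rank is at most $k$. This gives (i).
\end{proof}

Fix such a family. For a core $Z$, write $d_Z$ for its own edge metric. Choose a base vertex $z\in Z$, of degree at least three in $Z$ if there is such a vertex. Cutting $Z$ at $z$ and at all vertices of degree at least three divides it into \emph{arcs}. A count of Euler characteristics shows that there are at most $3k$ arcs.

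\begin{lemma}\label{coordlem}
For each core $Z$ there are non-empty subsets $S_1,\dots,S_{27k}$ of $Z$ such that
$$
\max_j|d_Z(u,S_j)-d_Z(v,S_j)|\geq\frac14 d_Z(u,v)\quad\text{for all }u,v\in Z.
$$
\end{lemma}

\begin{proof}
Divide each arc into at most three segments, each of which is a single edge or is at most half as long as the arc. Every segment is a geodesic in $Z$. Let the $S_j$ be the segments and their individual endpoints, repeated if necessary.

Put $r=d_Z(u,v)$, and let $S$ be a segment containing $u$. If $v\in S$, then the distances from $u$ and $v$ to an endpoint of $S$ differ by $r$. If $d_Z(v,S)\geq r/4$, then $S$ itself works. In the remaining case, the point of $S$ nearest to $v$ is an endpoint $p$. It satisfies $d_Z(v,p)<r/4$, and so $d_Z(u,p)>3r/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{foldprop}]
Form $H$ from $G$ by replacing each core $Z$ with a line segment $I_Z$ whose vertices are $0,1,\dots,\max_v d_Z(z,v)$. Edges outside the cores are retained, and one that ended at $v\in Z$ now ends at $d_Z(z,v)\in I_Z$. Let $\pi:G\to H$ be the resulting map, which is $1$-Lipschitz and onto.

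On each arc the function $d_Z(z,\cdot)$ takes every value at most twice. So the fibres of $\pi$ have at most $6k$ points, and $H$ has degree at most $6kd+2$.

Consider a cycle of $H$, allowing for the moment loops and double edges. If it misses all the $I_Z$, it comes from a cycle of $G$ that misses the cores. Otherwise, since it cannot be contained in an $I_Z$, it contains the image of an ear. In both cases its length exceeds $g$, by Lemma \ref{corelem}.

Next we define $\psi$. On the union $U$ of the cores, put $\psi_j(v)=d_Z(v,S_j)$ for $v\in Z$, with $S_j$ as in Lemma \ref{coordlem}. These values lie in $[0,2kg]$. A geodesic of $G$ of length at most $g$ between points of $U$ contains no ear, so it lies in a single core. It follows that $\psi_j$ is $2k$-Lipschitz on $U$ for the metric $d_G$. Extend it to a $2k$-Lipschitz function on $G$ by
$$
\psi_j(x)=\min_{v\in U}\big(\psi_j(v)+2k\,d_G(x,v)\big),
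$$
or put $\psi_j=0$ if $U$ is empty. With $\psi=(\psi_1,\dots,\psi_{27k})$, the upper bound in the proposition holds.

For the lower bound, take a geodesic in $H$ from $\pi(x)$ to $\pi(y)$, of length $r$. Its successive visits to the segments $I_Z$ are separated by ears, so there are at most $1+r/g$ visits. Replacing each visit with a path in the corresponding core gives a walk from $x$ to $y$ in $G$. If $r\geq g$, this shows that
$$
d_G(x,y)\leq r+2kg(1+r/g)\leq(4k+1)r.
$$
If there are no visits, then $d_G(x,y)\leq r$.

The case that remains is $r<g$ with exactly one visit. Say the walk enters the core $Z$ at $u$ and leaves it at $v$, so that $d_G(x,u)+d_G(v,y)\leq r$. By Lemma \ref{coordlem} and the Lipschitz bound on $\psi$,
\begin{align*}
d_G(x,y)&\leq r+d_Z(u,v)\leq r+4\|\psi(u)-\psi(v)\|_\infty\\
&\leq(8k+1)r+4\|\psi(x)-\psi(y)\|_\infty.
\end{align*}
This completes the proof.
\end{proof}

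\section{Estimates for random graphs}\label{countsec}

In this section we prove Propositions \ref{sparseprop} and \ref{countprop}. We use the configuration model, in which $d$ half-edges at each of $n$ vertices are paired uniformly at random. For fixed $d\geq3$, the result is a simple connected graph with probability bounded below for large $n$, and conditioning on this event gives $\Gnd$; see \cite[Sections 2.4 and 7.6]{Bol}.

Two standard consequences are all that we need. First, there is $\alpha=\alpha(d)>0$ such that, for large $n$ with $dn$ even, there are at least $\alpha^nn^{dn/2}$ connected $d$-regular graphs on $\{1,\dots,n\}$. Second, a given set of $e\leq n/4$ edges is present in $G$ with probability at most
\begin{equation}\label{edges}
C_d\Big(\frac{d^2}{dn-2e}\Big)^e\leq C_d\Big(\frac{2d}{n}\Big)^e.
\end{equation}

\begin{proof}[Proof of Proposition \ref{sparseprop}]
Suppose that $G$ is not $(k,\log n)$-sparse, where $k\geq1$. Deleting edges from a subgraph that witnesses this, we find a connected subgraph with rank exactly $k+1$, minimum degree at least two, and $e\leq\log n$ edges. It has $e-k$ vertices. It is also a subdivision of a multigraph with at most $3k$ edges, so there are at most $C_k(\log n)^{3k}$ possible isomorphism types.

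By line \eqref{edges}, each type occurs in $G$ with probability at most
$$
C_d\,n^{e-k}(2d/n)^e\leq C_d\,n^{\log(2d)-k}.
$$
Any $k>a+\log(2d)$ therefore works.
\end{proof}

\begin{proof}[Proof of Proposition \ref{countprop}]
We count the graphs that have an $\epsilon$-spread map $\phi$ to $B$, assuming that $(D+1)\epsilon\leq1$.

First choose a spanning tree, in at most $n^{n-2}$ ways. Next choose $\phi$ by working outwards along the tree from the vertex $1$, in at most $(D+1)^n$ ways. There remain $dn/2-n+1\geq n/2$ edges. Add them one at a time, always starting from the least vertex $x$ whose degree is still below $d$. The other endpoint must be mapped to $\phi(x)$ or to one of its neighbours, so there are at most $(D+1)\epsilon n$ choices for it.

The number of graphs is thus at most
$$
n^{n-2}(D+1)^n\big((D+1)\epsilon n\big)^{dn/2-n+1}\leq n^{dn/2}\big((D+1)^{3/2}\epsilon^{1/2}\big)^n.
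$$
It suffices to choose $\epsilon$ so that also $(D+1)^{3/2}\epsilon^{1/2}\leq\alpha/2$.
\end{proof}

\section{Expanders from property (T) groups}\label{tsec}

In this section we turn to Margulis-type expanders. Willett and Yu observe that those coming from property (T) groups cannot be used as the relator graphs in Gromov's construction \cite[Corollary 7.4]{WY2}. This leaves open whether they might occur in the resulting groups in some other way, or whether different relators might produce them. Part (i) below addresses the first possibility, and part (ii) addresses the second.

\begin{theorem}\label{tthe}
Let $\La$ be a group with property (T), and let $X=\sqcup X_n$ be a space of finite connected Schreier graphs of $\La$. Let $\Ga$ be the direct limit of a sequence of surjections $\Ga_1\to\Ga_2\to\cdots$ of finitely generated groups. Assume one of the following.
\begin{enumerate}[(i)]
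\item Each $\Ga_k$ coarsely embeds in Hilbert space, and each map $\Ga_k\to\Ga_{k+1}$ has free kernel.
\item Each $\Ga_k$ is hyperbolic, and $\La$ is a lattice in a connected simple Lie group with finite centre and real rank at least two.
\end{enumerate}
Then $X$ does not weakly embed in $\Ga$.
\end{theorem}

Case (i) applies when each step kills a free subgroup of a hyperbolic group under a sufficiently strong small cancellation condition. The kernel is then a free product of conjugates of that subgroup \cite{DGO}. Case (ii) places no condition on the relators.

We use two known results. Shalom proved that every discrete group with property (T) is a quotient of a finitely presented one \cite[Theorem 6.7]{Shalom}. For $\La$ as in (ii), a theorem of Adams \cite{Adams} says that every measurable cocycle from an ergodic probability measure preserving action of $\La$ to a hyperbolic group is cohomologous to one with values in a finite subgroup. See \cite{GHL} for the passage from the Lie group to its lattices. The use of (T) to compare nearby cocycles goes back to Popa; see \cite{Furman}.

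\begin{proof}
Suppose that $(\phi_n)$ is a weak embedding. This does not depend on the choice of finite generating set for $\La$. We may assume that $\La$ is finitely presented: in case (i) use Shalom's theorem, and in case (ii) it is automatic. Let $S$ be a finite symmetric generating set, and write the actions on the right.

The elements $\phi_n(x)^{-1}\phi_n(xs)$, for $s\in S$, lie in a finite subset of $\Ga$. Lift this set to $\Ga_1$. Reading the lifted elements around the defining relators of $\La$ and the words $ss^{-1}$, starting at any point of any $X_n$, gives only finitely many elements of $\Ga_1$. They are all trivial in $\Ga$, and hence in some $\Ga_k$. We thus obtain a finite set $F\subseteq\Ga_k$ and cocycles
$$
c_n:X_n\times\La\to\Ga_k
$$
such that $c_n(x,s)\in F$ for $s\in S$, and $c_n(x,\gamma)$ maps to $\phi_n(x)^{-1}\phi_n(x\gamma)$ for all $\gamma\in\La$.

Assume (i). Fix $x\in X_n$. Its stabilizer has property (T), and $c_n(x,\cdot)$ is a homomorphism on it. The image $K$ is finitely generated and trivial in $\Ga$, so it is trivial in some $\Ga_l$. If $l>k$, the image of $K$ in $\Ga_{l-1}$ is a free group with property (T), and so is trivial as well. By descending induction $K$ is trivial.

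It follows that $x\gamma\mapsto c_n(x,\gamma)$ is a well defined map $X_n\to\Ga_k$. Its fibres are contained in those of $\phi_n$, so these maps form a weak embedding of $X$ in $\Ga_k$. Compose with a coarse embedding in Hilbert space. The Poincar\'{e} inequality for the expander $X$ then puts half of each $X_n$ in a ball of fixed radius in $\Ga_k$. Some fibre contains a fixed proportion of $X_n$, which is a contradiction.

Assume (ii). Let $Y$ be the compact metrizable space of maps $f:\La\to\Ga_k$ such that $f(e)=e$ and $f(\gamma)^{-1}f(\gamma s)\in F$ for all $\gamma\in\La$ and $s\in S$. The group $\La$ acts on $Y$ by
$$
(f\cdot\gamma)(\delta)=f(\gamma)^{-1}f(\gamma\delta),
$$
and $c(f,\gamma)=f(\gamma)$ is a continuous cocycle. It defines an action on $Y\times\Ga_k$ by $(f,g)\cdot\gamma=(f\cdot\gamma,\,g\,c(f,\gamma))$.

For an invariant probability measure $\mu$ on $Y$, let $\theta_\mu$ be the state on $C^*_{max}(\La)$ given by the indicator function of $Y\times\{e\}$ in $L^2(Y\times\Ga_k)$. Explicitly,
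$$
\theta_\mu(\gamma)=\mu\{f~|~f(\gamma)=e\}.
$$
The sets on the right are open and closed, so $\theta_\mu$ depends weak-$*$ continuously on $\mu$. Let $p\in C^*_{max}(\La)$ be the Kazhdan projection. It is the norm limit of the powers $\nu^j$, where $\nu$ is the lazy simple random walk on $\La$.

We claim that $\theta_\mu(p)>0$ for every $\mu$. By ergodic decomposition we may assume that $\mu$ is ergodic. Adams's theorem gives a finite subgroup $K\leq\Ga_k$ and a measurable map $b:Y\to\Ga_k$ such that $b(f)c(f,\gamma)b(f\cdot\gamma)^{-1}\in K$ almost everywhere. The sets
$$
\{(f,g)~|~g\,b(f)^{-1}\in g_0K\},\qquad g_0\in\Ga_k,
$$
are then invariant, have finite measure, and cover $Y\times\Ga_k$. One of them meets $Y\times\{e\}$ in positive measure. The indicator function of $Y\times\{e\}$ thus has a non-zero invariant component, which proves the claim. By compactness, $\theta_\mu(p)$ is bounded below by a positive constant independent of $\mu$.

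Now let $\mu_n$ be the image of the uniform measure on $X_n$ under the equivariant map $x\mapsto c_n(x,\cdot)$. If $c_n(x,\gamma)=e$, then $\phi_n(x\gamma)=\phi_n(x)$. The lazy random walk equidistributes on $X_n$, so
$$
\theta_{\mu_n}(p)=\lim_{j\to\infty}\theta_{\mu_n}(\nu^j)\leq\frac{|\{(x,y)~|~\phi_n(x)=\phi_n(y)\}|}{|X_n|^2}\leq\max_g\frac{|\phi_n^{-1}(g)|}{|X_n|}.
$$
The right hand side tends to zero, and we have a contradiction.
\end{proof}

\begin{remark}
Hyperbolicity was used only through the conclusion of Adams's theorem. By \cite{GHL}, the groups $\Ga_k$ in case (ii) may therefore also be mapping class groups or outer automorphism groups of free groups.
\end{remark}

We end with two problems that these arguments leave open.

\begin{problem}
Can the graphs $SL_3(\Z/p\Z)$, for infinitely many primes $p$, be coarsely embedded in a countable group?
\end{problem}

Case (ii) of Theorem \ref{tthe} says nothing about rank one lattices. Case (i) shows that an embedding of their quotients in a limit of hyperbolic groups would need kernels that are not free.

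\begin{problem}
Can some box space of a cocompact lattice in $Sp(n,1)$, $n\geq2$, be coarsely embedded in a countable group?
\end{problem}

A positive answer to either question would solve \cite[Problem 7.7]{WY2}.

\end{document}
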